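# The Griffiths–Harris degree conjecture and an integral Noether–Lefschetz theorem for Deligne cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^4$ be a very general hypersurface of degree $d\ge 6$. We prove that the degree of every curve on $X$ is divisible by $d$, and that the Abel–Jacobi map of $X$ is zero. Both statements were conjectured by Griffiths and Harris in 1985. We prove their analogues in every odd dimension, in the optimal range of degrees. This determines which very general hypersurfaces of odd dimension satisfy the integral Hodge conjecture. We also prove a version for sufficiently ample complete intersections in any smooth projective variety.

## 1. Introduction

### 1.1. The problem and previous results

We work over $\mathbb C$. The Deligne cycle class
$$\mathrm{cl}_{\mathcal D}\colon CH^m(X)\to H^{2m}_{\mathcal D}(X,\mathbb Z(m))$$
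combines the integral cohomology class of a cycle with its Abel–Jacobi invariant. Hopkins and Quick [HQ] refined it through complex cobordism, to capture more of the integral information in algebraic cycles. The basic problem is to determine the images of these maps.

With integer coefficients, this has been open already for a very general hypersurface $X\subset\mathbb P^4$ of degree $d\ge6$. Looking for an analogue of the Noether–Lefschetz theorem, Griffiths and Harris [GH] made a series of conjectures about such $X$, including these two.

* **(GH1)** The degree of every curve on $X$ is divisible by $d$.
* **(GH2)** The Abel–Jacobi map on $CH^2(X)_{\rm hom}$ is zero.

The best previous results known to us are as follows.

* Kollár [Ko] found nontrivial divisibility for certain composite degrees; see also [DHS]. Paulsen [Pa] proved (GH1) for a set of degrees of density about $1.6\%$, the smallest being $5005$. No prime degree was known.
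* Wu [Wu] proved that every curve on $X$ has degree at least $d$. Chen, Church and Zhao [CCZ] proved the corresponding inequality for complete intersections of large multidegree.
* Green and Voisin [Gr] proved (GH2) up to torsion. Nori [No], Green and Müller-Stach [GM], and Nagel [Na] generalized this, with rational coefficients.

### 1.2. New results

**Theorem 1.1.** *Let $m\ge2$, and let $X\subset\mathbb P^{2m}$ be a very general hypersurface of degree $d\ge 2+\frac4{m-1}$. Then:*

1. *every subvariety of $X$ of dimension $m-1$ has degree divisible by $d$;*
2. *the Abel–Jacobi map $CH^m(X)_{\rm hom}\to J^{2m-1}(X)$ is zero.*

*In particular, (GH1) and (GH2) hold for every $d\ge6$.*

The bound is optimal for (1): if $2\le d<2+\frac4{m-1}$, then $X$ contains a linear space of dimension $m-1$ [DM]. The group $H^{2c}(X,\mathbb Z)$ is generated by a power of the hyperplane class for $c<m$, and by a class of degree one for $m\le c\le 2m-1$. This gives a classification.

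**Corollary 1.2.** *A very general hypersurface of odd dimension $n\ge3$ and degree $d$ satisfies the integral Hodge conjecture if and only if $d\le2$ or*
$$(n,d)\in\{(3,3),(3,4),(3,5),(5,3),(7,3)\}.$$

Thus the conjecture fails for many Fano hypersurfaces, including very general cubics of odd dimension at least $9$. It also fails for very general quartic and quintic fivefolds, a case recorded as unknown in [V3, Remark 5.3].

**Theorem 1.3.** *Let $Y\subset\mathbb P^N$ be a smooth projective variety of dimension $2m-1+r$, with $m\ge2$ and $r\ge1$. Let $X\subset Y$ be a very general complete intersection of $r$ hypersurfaces, all of sufficiently large degree. Then*
$$\mathrm{cl}_{\mathcal D}\big(CH^m(X)\big)\subset \operatorname{Im}\big(H^{2m}_{\mathcal D}(Y,\mathbb Z(m))\to H^{2m}_{\mathcal D}(X,\mathbb Z(m))\big).$$

In projective space, vanishing up to torsion always implies the integral statement, outside a short list of multidegrees.

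**Theorem 1.4.** *Let $m\ge2$ and $2\le d_1\le\dots\le d_r$, and assume*
$$\sum_i(d_i-1)+(m-2)(d_r-2)\ge4.\tag{1}$$
*Suppose that the Abel–Jacobi map on $CH^m(X)_{\rm hom}$ has torsion image for very general complete intersections $X\subset\mathbb P^{2m-1+r}$ of this multidegree. Then, for very general $X$, this map is zero and every subvariety of dimension $m-1$ has degree divisible by $d_1\cdots d_r$.*

Condition (1) excludes only intersections of at most three quadrics, threefolds of type $(3)$, $(4)$ or $(2,3)$, and cubic fivefolds. Explicit ranges in which the torsion hypothesis holds are given in [Na].

We can also determine the image of the Hopkins–Quick map.

**Corollary 1.5.** *Let $X\subset\mathbb P^4$ be very general of degree $d\ge6$. The image of $\Omega^*(X)\to MU_{\mathcal D}^{2*}(*)(X)$ is the free module over the Lazard ring on the classes of $X$, a hyperplane section, a plane section and a point. It injects into $MU^{2*}(X)$. Hence the generalized Abel–Jacobi map of [HQ] vanishes on $X$.*

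We do not prove the stronger conjecture $CH^2(X)\cong\mathbb Z$ of [GH], nor the analogue of (GH1) for curves on hypersurfaces of dimension at least four [Pa]. The strongest conjecture of [GH], that every curve on $X$ is cut out by a surface, is false [V1].

### 1.3. The method

Let $X$ be as in Theorem 1.1. By the Green–Voisin theorem, each cycle of codimension $m$ determines a homomorphism
$$\theta\colon H_{2m}(\mathbb P^{2m},X;\mathbb Z)\to\mathbb Q/\mathbb Z .$$
The source is an extension of $H_{2m-1}(X,\mathbb Z)$ by $\mathbb Z/d$. The map $\theta$ records both the degree modulo $d$ and the Abel–Jacobi invariant.

When $X$ acquires the singularity $x_1\cdots x_{2m}=0$, a real torus shrinks to a point. This torus can be moved off any proper subvariety, and a weight argument shows that $\theta$ kills the cone over it. The argument survives arbitrary finite base change, so it applies to every monodromy translate of $\theta$. Finally, the translates of the cone generate the relative homology over $\mathbb Z$. Hence $\theta=0$.

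The idea of approaching (GH1) through the Abel–Jacobi map goes back to [GH]. Our combination of a local constraint with large monodromy is inspired by Bloch and Esnault [BE], who used ordinary reduction to exclude torsion in Chow groups. Their result does not give (GH2), because a cycle with torsion Abel–Jacobi invariant is not known to be torsion.

Besides Lefschetz theory and mixed Hodge theory, the proofs of the three theorems use two published results.

**Green–Voisin theorem** ([Gr]; see also [V2, Chapter 7]). *For $X$ as in Theorem 1.1, the Abel–Jacobi map on $CH^m(X)_{\rm hom}$ has torsion image.*

**Nori's connectivity theorem** ([No]). *Fix $Y$, and let $\mathcal X_B\to B$ be the family of smooth $n$-dimensional complete intersections in $Y$ of a given multidegree. If all degrees are sufficiently large, then for every smooth morphism $S\to B$,*
$$H^k(Y\times S,\mathcal X_S;\mathbb Q)=0\qquad(k\le2n).$$

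## 2. Set-up

Throughout, $m\ge2$ and $n=2m-1$. Homology has integer coefficients. Cohomology has rational coefficients unless indicated, so $H^k=\operatorname{Hom}(H_k,\mathbb Q)$. Relative cohomology groups of varieties carry Deligne's mixed Hodge structures [De], with filtrations $W$ and $F$. Morphisms of mixed Hodge structures are strict for both.

Let $Y\subset\mathbb P^N$ be smooth, connected and projective of dimension $n+r$. Put
$$P=\bigoplus_{i=1}^rH^0(Y,\mathcal O(d_i)),$$
and let $\mathcal X\subset Y\times P$ be the universal zero scheme. Let $B\subset P$ be the open set of those $b=(f_1,\dots,f_r)$ for which $X_b$ is smooth of dimension $n$. The groups
$$E_b=H_{2m}(Y,X_b)$$
form a local system on $B$.

### 2.1. A monodromy lemma

Call $\Gamma\in E_b$ **unimodular** if $\partial\Gamma\cdot\gamma=\pm1$ for some $\gamma\in\ker(H_n(X_b)\to H_n(Y))$.

**Lemma 2.1.** *The monodromy orbit of a unimodular class generates $E_b$ as an abelian group.*

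*Proof.* By parallel transport we may take $b$ general. Then $Y'=\{f_1=\dots=f_{r-1}=0\}$ is smooth of dimension $2m$. Write $X=X_b$. By the Lefschetz hyperplane theorem, $H_{2m}(Y',X)\to H_{2m}(Y,X)$ is surjective and $H_n(Y')\to H_n(Y)$ is injective. So we may replace $Y$ by $Y'$ and vary only $f_r$.

We use three classical facts about the thimbles $\Delta_i\in H_{2m}(Y,X)$ of a general pencil through $X$ (see [La, §§3, 5–7]).

(i) *The thimbles generate $H_{2m}(Y,X)$.* If $X'$ is another smooth member of the pencil, they generate $H_{2m}(Y\setminus X',X\setminus X')$. This group surjects onto $H_{2m}(Y,X)$, because the next term of the Gysin sequence is $H_{2m-2}(X',X\cap X')=0$.

(ii) *Any two thimbles are conjugate under monodromy, up to sign.* A thimble is determined up to sign by a path to a one-nodal member of the linear system. These members form the smooth locus of the dual hypersurface, which is connected.

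(iii) *The loop associated with $\Delta_i$ acts by the Picard–Lefschetz formula*
$$\Gamma\longmapsto\Gamma\pm(\partial\Gamma\cdot\partial\Delta_i)\,\Delta_i .$$

Let $M$ be the subgroup generated by the orbit of $\Gamma$. By (iii) and (ii), $M$ contains $(\partial\Gamma\cdot\partial\Delta_i)\Delta_j$ for all $i,j$. By (i), $\gamma$ is an integer combination of the $\partial\Delta_i$. Hence $M$ contains every $\Delta_j$, and (i) finishes the proof. ∎

### 2.2. Deep classes

Suppose that a locally closed subvariety $\mathcal V\subset Y\times T$ is smooth over a smooth variety $T$, and let $0\in T$. A local trivialization moves any compact subset of the fibre $V_0$ into nearby fibres. Hence a class $\Gamma\in H_{2m}(Y,V_0)$ gives classes $\Gamma_t\in H_{2m}(Y,V_t)$ for $t$ near $0$, by adding the trace of the moving boundary. We call these its **displacements**. Their germ at $0$ depends only on $\Gamma$.

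Let $b_0\in P$, and let $V\subset X_{b_0}$ be a Zariski open subset along which $\mathcal X\to P$ is smooth. No condition is imposed on the rest of $X_{b_0}$. The displacements of $\Gamma\in H_{2m}(Y,V)$ define a flat section $\Gamma_b$ of $E$ over the intersection of $B$ with a small ball around $b_0$. This intersection is connected, so if one $\Gamma_b$ is unimodular then all are.

**Definition 2.2.** A class $\Gamma\in H_{2m}(Y,V)$ is **deep** if the following holds. For every Zariski closed $Z\subset V$ of dimension at most $m-1$, it is the image of a class in $H_{2m}(Y,V\setminus Z)$ on which $W_{2m}H^{2m}(Y,V\setminus Z)$ vanishes.

Our key hypothesis on $(Y,d_1,\dots,d_r)$ is:

> $(\star)$ For some $b_0$ and $V$, there is a deep class in $H_{2m}(Y,V)$ whose displacements are unimodular.

## 3. The integrality theorem

An **admissible family** consists of a smooth morphism $S\to B$, with $S$ a connected variety, and a Zariski open subset $\mathcal U\subset\mathcal X_S$, such that:

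* $Z_s=X_s\setminus U_s$ has dimension at most $m-1$ for every $s$;
* $\mathcal U$ is the complement of a relative simple normal crossing divisor in a smooth projective $S$-scheme.

Then $\mathcal U\to S$ is a topological fibre bundle. The groups $H^k(U_s)$, $H^k(Y,U_s)$ and $H^k(X_s,U_s)$ form local systems, and the Hodge filtration on $H^k(U_s,\mathbb C)$ varies holomorphically.

By duality, $H_k(X_s,U_s)=0$ for $k<2m$. Also, $H^{2m}(X_s,U_s;\mathbb Z)$ is the group of codimension $m$ cycles supported on $Z_s$, and it has Hodge type $(m,m)$. Write
$$\rho\colon H^{2m}(Y,U_s)\to H^{2m}(X_s,U_s)$$
for restriction. Its kernel is a quotient of $H^{2m}(Y,X_s)$. Since $Y$ and $X_s$ are projective, it follows that
$$H^{2m}(Y,U_s)=W_{2m}H^{2m}(Y,U_s).\tag{2}$$

**Theorem 3.1.** *Assume $(\star)$. Let $(S,\mathcal U)$ be an admissible family. Let $\beta$ be a global section of the local system $H^{2m}(Y,U_s)$ such that $\rho(\beta_s)$ is a cycle with integer coefficients. Then $\beta_s$ takes integer values on $H_{2m}(Y,U_s)$ for every $s$.*

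We first prove a specialization lemma.

**Lemma 3.2.** *Let $T$ be a smooth connected affine curve, $0\in T$, and $T^*=T\setminus\{0\}$. Let $\mathcal V\subset Y\times T$ be locally closed and smooth over $T$. Suppose that its restriction $\mathcal V^*$ to $T^*$ is a fibre bundle, and that the groups $H^{2m}(Y,V_t)$, $t\in T^*$, have weights at most $2m$.*

*Let $\beta$ be a global section of the local system formed by these groups. Then there is $\beta_0\in W_{2m}H^{2m}(Y,V_0)$ such that, for each $\Gamma\in H_{2m}(Y,V_0)$ and all $t\neq0$ sufficiently near $0$,*
$$\langle\beta_0,\Gamma\rangle=\langle\beta_t,\Gamma_t\rangle .$$

*Proof.* Shrink $T$ so that $0$ is the reduced zero scheme of a regular function $\tau$. The curve $T^*$ has the homotopy type of a graph. By the Leray spectral sequence, $\beta$ therefore comes from a class
$$\tilde\beta\in H^{2m}(Y\times T^*,\mathcal V^*).$$
Restriction to a fibre is strict for $W$, so we may choose $\tilde\beta\in W_{2m}$.

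The class $\kappa=[d\tau/(2\pi i\tau)]\in H^1(T^*)$ lies in $W_2$. Consider the residue map
$$\operatorname{Res}\colon H^{2m+1}(Y\times T^*,\mathcal V^*)\to H^{2m}(Y,V_0).$$
It lowers weights by $2$. Indeed, on logarithmic de Rham complexes it is given by the Poincaré residues along $Y\times\{0\}$ and $V_0$. These commute with pull-back, because $\tau$ is a reduced equation for both divisors. Thus $\beta_0=\operatorname{Res}(\kappa\cup\tilde\beta)$ lies in $W_{2m}$.

Topologically, $\operatorname{Res}$ is the transpose of the map sending $\Gamma$ to the tube swept out by the $\Gamma_t$ over a small circle around $0$. The class $\kappa$ has integral $1$ on that circle. So the value of $\kappa\cup\tilde\beta$ on the tube is $\langle\tilde\beta,\Gamma_t\rangle$, as required. ∎

*Proof of Theorem 3.1.*

**Step 1: the obstruction.** There is an exact sequence
$$H_{2m}(X_s,U_s)\to H_{2m}(Y,U_s)\to H_{2m}(Y,X_s)\to0 .$$
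By hypothesis, $\beta_s$ is integral on the first term. Its reduction modulo $\mathbb Z$ therefore defines
$$\theta_s\in\operatorname{Hom}(H_{2m}(Y,X_s),\mathbb Q/\mathbb Z).$$
We must show that $\theta_s=0$.

The section $\theta$ is flat and has finite order, say $e$. So it lifts $S\to B$ to the finite covering of $B$ with fibres $\operatorname{Hom}(E_b,\frac1e\mathbb Z/\mathbb Z)$. Let $\tilde B$ be the connected component containing the image. Each fibre $\tilde B_b$ is one monodromy orbit in $\operatorname{Hom}(E_b,\mathbb Q/\mathbb Z)$.

By the Riemann existence theorem, $\tilde B$ is an irreducible variety, finite étale over $B$, and $\theta\colon S\to\tilde B$ is a morphism. It is dominant because $S\to B$ is. Choose a dense Zariski open $B^\circ\subset B$ over which it is surjective.

**Step 2: approaching the degenerate fibre.** Take $b_0,V,\Gamma$ as in $(\star)$. Choose a line $\ell\subset P$ through $b_0$ that meets $B^\circ$, and a small punctured disc $D^*\subset\ell\cap B^\circ$ around $b_0$. We claim that
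$$a(\Gamma_b)=0\qquad\text{for all } b\in D^*\text{ and all } a\in\tilde B_b.\tag{3}$$

The function $a\mapsto a(\Gamma_b)$ is constant on each connected component of $\tilde B|_{D^*}$. Fix one component. It is a punctured neighbourhood of a point at infinity of an irreducible component $L$ of the curve $\tilde B|_{\ell\cap B^\circ}$.

Choose an irreducible curve in $S$ that dominates $L$. Its smooth completion surjects onto that of $L$. We obtain a smooth affine curve $T$, a point $0\in T$, a morphism $T\to\ell$ sending $0$ to $b_0$, and a lift $T^*\to S$, such that $\theta_t$ lies in the chosen component for $t$ near $0$. It suffices to show that $\theta_t(\Gamma_t)=0$ for such $t$.

**Step 3: specialization.** Let $\mathcal Z$ be the closure of $\mathcal X_{T^*}\setminus\mathcal U_{T^*}$ in $\mathcal X_T$. It has dimension at most $m$ and no component over $0$. So its fibre $Z_0$ has dimension at most $m-1$. The open subset
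$$\mathcal V=\mathcal U_{T^*}\cup(V\setminus Z_0)\subset\mathcal X_T$$
is smooth over $T$. By (2), Lemma 3.2 applies and gives $\beta_0\in W_{2m}H^{2m}(Y,V\setminus Z_0)$.

Since $\Gamma$ is deep, it has a lift $\tilde\Gamma\in H_{2m}(Y,V\setminus Z_0)$ with $\langle\beta_0,\tilde\Gamma\rangle=0$. For $t$ near $0$, the displacement $\tilde\Gamma_t\in H_{2m}(Y,U_t)$ lifts $\Gamma_t$, and $\langle\beta_t,\tilde\Gamma_t\rangle=0$. This proves (3).

**Step 4: monodromy.** Fix $b\in D^*$. The set $\tilde B_b$ is stable under monodromy. By (3), each of its elements therefore kills the whole orbit of $\Gamma_b$. That orbit generates $E_b$ by Lemma 2.1. So $\tilde B$ is the zero section, and $\theta=0$. ∎

## 4. Construction of deep classes

We give two constructions. Either one suffices for (GH1) and (GH2).

In both we check unimodularity along a path $b_\lambda\in P$, $\lambda\ge0$. For small $\lambda>0$ we find a compact oriented $n$-manifold $R_\lambda$ in the smooth locus of $X_{b_\lambda}$. It will be null-homologous in $Y$, and will meet the displaced boundary of $\Gamma$ transversally in one point. Displacing both cycles to a nearby smooth fibre then proves unimodularity.

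### 4.1. Vanishing tori

**Proposition 4.1.** *Condition $(\star)$ holds for every $Y$ if $d_r\ge2m+1$.*

*Proof.* Choose $f_1,\dots,f_{r-1}$ cutting out a smooth $2m$-fold $Y'\subset Y$. Choose general linear forms $l_0,\dots,l_{2m}$, and a point $p\in Y'$ at which $l_1,\dots,l_{2m}$ vanish. The functions $x_i=l_i/l_0$ are local coordinates at $p$. After rescaling, they identify a neighbourhood $O$ of $p$ in $Y'$ with the polydisc $\{|x_i|<2\}$. Define $b_\lambda$ by taking
$$f_r=l_0^{d_r}\big(x_1\cdots x_{2m}(1-x_1-\dots-x_{2m})-\lambda\big).$$

The smooth connected $n$-fold $\bar V=Y'\cap\{l_{2m}=0\}$ is a reduced component of $X_{b_0}$. Let $V\subset\bar V$ be the complement of the other components. Put $c=1/(4m)$ and
$$\delta=\{x_{2m}=0,\ |x_1|=\dots=|x_n|=c\}\subset V\cap O .$$
Let $\Gamma\in H_{2m}(Y,V)$ be the cone over this torus with vertex $p$.

*Unimodularity.* For small $\lambda>0$, displace $\delta$ by keeping $x_1,\dots,x_n$ fixed and solving for the small root $x_{2m}$. Let $R_\lambda$ be the intersection of $X_{b_\lambda}$ with the real simplex $\{x_i>0,\ \sum x_i<1\}\subset O$. It is a compact regular level set, and it bounds in $O$. It meets the displaced torus in exactly one point, where $x_1=\dots=x_n=c$. In the local coordinates $x_1,\dots,x_n$, the two tangent spaces there are $\mathbb R^n$ and $i\mathbb R^n$. So the intersection is transverse.

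*Deepness.* Let $U=V\setminus Z$, with $Z$ as in Definition 2.2. Choose a birational morphism $\mu\colon\tilde V\to\bar V$, with $\tilde V$ smooth and projective, that is an isomorphism over $U$ and for which $D=\tilde V\setminus U$ is a simple normal crossing divisor.

Choose positive real numbers $w_1,\dots,w_n$ that are linearly independent over $\mathbb Q$. Consider the tori
$$\delta(\varepsilon)=\{|x_i|=\varepsilon^{w_i},\ 1\le i\le n\}\subset\bar V\cap O .$$
A nonzero holomorphic germ $g=\sum c_ax^a$ on $\bar V$ at $p$ has a unique nonzero term for which $a\cdot w$ is minimal. For that term,
$$g=c_ax^a(1+o(1))\quad\text{uniformly on }\delta(\varepsilon)\text{ as }\varepsilon\to0.\tag{4}$$

Apply (4) to a nonzero germ vanishing on $\bar V\setminus U$. It shows that $\delta(\varepsilon)\subset U$ for all sufficiently small $\varepsilon$, say $\varepsilon\le\varepsilon_0$. Next apply (4) to the nonzero homogeneous coordinates of the rational map $\mu^{-1}$, and divide them all by the leading monomial of least weight. Each quotient converges uniformly to a constant, and not all these constants are zero. Hence the tori $\mu^{-1}(\delta(\varepsilon))$ converge uniformly to a single point $q\in\tilde V$.

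The union of $q$ and these tori for $\varepsilon\le\varepsilon_0$ is therefore a cone. It defines a class
$$\tilde\Gamma\in H_{2m}(\tilde V,U).$$
Its image in $H_{2m}(Y,V)$ is $\Gamma$, because $O$ is contractible and all the tori $\{x_{2m}=0,\ |x_i|=c_i\}$ with $0<c_i\le c$ lie in $V$. By functoriality of weights, it remains to show that $W_{2m}H^{2m}(\tilde V,U)$ kills $\tilde\Gamma$.

Let $D_j$ be the components of $D$. By [De, III, 8.2.5] and duality, $W_{2m}H^{2m}(\tilde V,U)$ is the sum of the images of the groups
$$H^{2m}(\tilde V,\tilde V\setminus D_j)\cong H^{2m-2}(D_j)(-1).$$
The class $\tilde\Gamma$ does not change when $\varepsilon_0$ decreases. So it comes from $H_{2m}(O',O'\cap U)$, where $O'$ is a small polydisc around $q$ adapted to $D$. Each $O'\cap D_j$ is empty or contractible. Since $m\ge2$,
$$H^{2m}(O',O'\setminus D_j)\cong H^{2m-2}(O'\cap D_j)=0 .$$
Thus all these images kill $\tilde\Gamma$. ∎

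### 4.2. Low degrees

The next lemma replaces the torus argument in the Fano range.

**Lemma 4.2.** *Let $V$ be a smooth variety of dimension $n$ with $CH^m(V)=0$ and $W_{2m}H^n(V)=0$. Let $Z\subset V$ be closed of dimension at most $m-1$, and put $U=V\setminus Z$. Then every $\delta\in H_n(V)$ lifts to a class in $H_n(U)$ that is killed by $W_{2m}H^n(U)$.*

*Proof.* Let $Z_1,\dots,Z_k$ be the components of $Z$ of dimension $m-1$. We have the residue sequence
$$0\to H^n(V,\mathbb Z)\to H^n(U,\mathbb Z)\to\bigoplus_i\mathbb Z[Z_i].$$
We first construct classes $\epsilon_i\in H^n(U,\mathbb Z)$ with residue $[Z_i]$ and with rational image in $W_{2m}$.

Since $CH^m(V)=0$, we can write $Z_i=\sum_jp_{j*}\operatorname{div}(g_j)$. Here $p_j\colon M_j\to V$ is proper, $M_j$ is smooth of dimension $m$, and $g_j$ is a nonzero rational function on $M_j$. Remove from $U$ the images of the supports of all $\operatorname{div}(g_j)$, and call the result $U'$. Each $g_j$ is a unit on $p_j^{-1}(U')$, so we can form
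$$\sum_jp_{j*}\Big[\frac{dg_j}{2\pi i\,g_j}\Big]\in H^n(U',\mathbb Z).$$
This class has weight at most $2+2(m-1)=2m$, and its residue is $[Z_i]$. It therefore extends to a class $\epsilon_i$ on $U$. The map $H^n(U)\to H^n(U')$ is injective, because $U\setminus U'$ has codimension at least $m$. By strictness, $\epsilon_i$ lies in $W_{2m}$.

Since $W_{2m}H^n(V)=0$, the residue map is injective on $W_{2m}H^n(U)$. So the $\epsilon_i$ span that space.

Finally, $H_n(V,U)=0$, so $\delta$ has a lift $\delta'\in H_n(U)$. Let $\sigma_i$ be a small sphere linking $Z_i$, oriented so that $\langle\epsilon_i,\sigma_i\rangle=1$. It bounds in $V$, and $\langle\epsilon_j,\sigma_i\rangle=0$ for $j\ne i$. The required lift is $\delta'-\sum_i\langle\epsilon_i,\delta'\rangle\sigma_i$. ∎

**Proposition 4.3.** *Condition $(\star)$ holds for $Y=\mathbb P^{n+r}$ whenever $2\le d_1\le\dots\le d_r$ satisfy (1).*

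*Proof.* Use coordinates $x_1,\dots,x_4$ and $u_i,v_i$ $(1\le i\le m-2)$ on $\mathbb A^{2m}$. Put $x_5=1-\lambda(x_1+\dots+x_4)$, and define
$$V_\lambda=\Big\{x_1x_2x_3x_4x_5=1+\sum_iu_iv_i\Big\}.$$
This is smooth for small $\lambda\ge0$. Indeed, the only nonzero critical value of $x_1\cdots x_5$ is $5^{-5}\lambda^{-4}$ when $\lambda\neq0$, and there is none when $\lambda=0$.

*Realizing the multidegree.* We embed $V_\lambda$ in $\mathbb A^{n+r}$ as the zero scheme of equations of degrees at most $d_1,\dots,d_r$. The embedding and the equations will depend polynomially on $\lambda$.

Suppose first that $\sum(d_i-1)\ge4$. Start with the product $x_1\cdots x_5$ of five affine-linear factors. For $i=1,\dots,r-1$, replace $d_i$ of the factors, or all of them if fewer remain, by a new variable $y_i$. Add the equation saying that $y_i$ is their product. At the end at most $d_r$ factors remain, so the original equation has degree at most $d_r$.

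The other cases allowed by (1) are the types $(4)$ and $(2,3)$ with $m\ge3$, and the type $(3)$ with $m\ge4$. For $m\ge3$, the invertible substitution
$$u_1\mapsto u_1+x_1x_2,\qquad v_1\mapsto v_1+x_3x_4x_5$$
turns the equation into
$$1+\sum_iu_iv_i+v_1x_1x_2+u_1x_3x_4x_5=0 .$$
This gives type $(4)$. Introducing $y=x_4x_5$ gives type $(2,3)$. For $m\ge4$, the further substitution
$$u_2\mapsto u_2-u_1x_3,\qquad v_2\mapsto v_2+x_4x_5$$
cancels the quartic term and gives type $(3)$.

Homogenizing to degrees $d_i$, we obtain $b_\lambda\in P$ with $X_{b_\lambda}\cap\mathbb A^{n+r}\cong V_\lambda$. Take $V=V_0$, and set
$$\delta=V_0\cap\{v=-\bar u,\ \|u\|\le1,\ |x_1|=|x_2|=|x_3|=|x_4|\}.$$
On this set $x_1x_2x_3x_4=1-\|u\|^2$. It is a $3$-torus if $m=2$, and the join of a $3$-torus with $S^{2m-5}$ otherwise. In either case it is a compact $n$-cycle. Let $\Gamma\in H_{2m}(Y,V_0)$ be the class of a chain in $\mathbb A^{n+r}$ bounding it.

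*Unimodularity.* For small $\lambda\ge0$, put
$$R_\lambda=V_\lambda\cap\{v=\bar u,\ x_1,\dots,x_4\in\mathbb R_{>0}\}.$$
Each $R_\lambda$ is an oriented $n$-manifold, being a regular level set. On it, $0<x_5\le1$ and $x_1x_2x_3x_4\ge1$. So the $R_\lambda$ form a smooth family that is closed in the family of the $V_\lambda$.

The cycle $\delta$ meets $R_0$ only at $x=(1,1,1,1)$, $u=v=0$. There $R_0$ is totally real and $T\delta=i\,TR_0$, so the intersection is transverse. Hence the displacement of $\delta$ meets $R_\lambda$ transversally in one point for small $\lambda$. For $\lambda>0$, the inequality $x_5>0$ bounds $x$, and the equation then bounds $u$. So $R_\lambda$ is compact. It is null-homologous in $Y$ because $n$ is odd.

*Deepness.* Write $V^{(m)}$ for $V_0$. We claim that $CH^m(V^{(m)})=0$ and that $H^{2m-1}(V^{(m)})$ is pure of weight $2m+2$. This is clear for $V^{(2)}\cong\mathbb G_m^3$.

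For $m\ge3$, the divisor $\{u_{m-2}=0\}$ in $V^{(m)}$ is $V^{(m-1)}\times\mathbb A^1$. Its complement is $\mathbb A^{2m-2}\times\mathbb G_m$. The localization and Gysin sequences give surjections
$$CH^{m-1}(V^{(m-1)})\to CH^m(V^{(m)}),\qquad H^{2m-3}(V^{(m-1)})(-1)\to H^{2m-1}(V^{(m)}).$$
The claim follows by induction.

Lemma 4.2 therefore applies to $V_0$. Given $U=V_0\setminus Z$, it provides a lift of $\delta$ in $H_n(U)\cong H_{2m}(\mathbb A^{n+r},U)$. The image of this lift in $H_{2m}(Y,U)$ lifts $\Gamma$. It is killed by $W_{2m}$, because
$$H^{2m}(Y,U)\to H^{2m}(\mathbb A^{n+r},U)\cong H^n(U)$$
preserves $W$. ∎

## 5. Proofs of the main results

### 5.1. Spreading out

Let $k\subset\mathbb C$ be a countable algebraically closed field over which $Y\subset\mathbb P^N$ is defined. We prove the theorems for $X=X_b$, where $b$ lies on no proper closed subvariety of $P$ defined over $k$.

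Let $Z\subset X$ be closed of pure codimension $m$. Its components, and a log resolution of $(X,Z)$ that is an isomorphism over $U=X\setminus Z$, are defined over a finitely generated extension $K\subset\mathbb C$ of $k(b)$. Spread them out over a $k$-variety with function field $K$. Shrink this variety using generic smoothness and generic flatness, and extend scalars to $\mathbb C$.

This gives an admissible family $(S,\mathcal U)$. The inclusion $K\subset\mathbb C$ defines a point $s_0\in S$ with fibre $(X,U)$. Every cycle $z$ supported on $Z$ extends to a class in $H^{2m}(\mathcal X_S,\mathcal U;\mathbb Z)$, and hence to a flat family of classes $z_s$.

### 5.2. Proof of Theorems 1.4 and 1.1

Recall the description of the Abel–Jacobi map by extensions ([Ja, §9]). Let $\xi$ be a homologically trivial cycle supported on $Z$, and consider
$$0\to H^n(X)\to H^n(U)\to H^{2m}(X,U).$$
Up to sign, $AJ(\xi)$ is the difference between an integral lift of $\xi$ and a lift in $F^mH^n(U,\mathbb C)$. So $AJ(\xi)$ is torsion exactly when $\xi$ has a rational lift in $F^m$. It is zero exactly when $\xi$ has an integral lift in $F^m$. A rational lift in $F^m$ is unique, because $H^n(X,\mathbb Q)\cap F^m=0$.

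Now let $Y=\mathbb P^{n+r}$ and $d=d_1\cdots d_r$. Let $z$ be a cycle of codimension $m$ and degree $e$ on $X$. Choose a linear space $\Lambda\subset Y$ of codimension $m$, defined over $k$, and put $C=X\cap\Lambda$. The cycle
$$\xi=d\,z-e\,C$$
has degree zero. It is homologically trivial by the Lefschetz theorem. Spread out $Z=|z|\cup C$ as in §5.1, so that $U_s\cap\Lambda=\emptyset$ for all $s$.

By hypothesis, $AJ(\xi_s)$ is torsion for $s$ outside a meagre subset of $S$. Over a small ball in $S$ there are countably many flat rational lifts of $\xi_s$ to $H^n(U_s)$. Each lies in $F^m$ on a closed analytic subset. By Baire's theorem, one lies in $F^m$ on the whole ball. By uniqueness, these local lifts glue to a global flat section
$$\gamma_s\in H^n(U_s,\mathbb Q)\cap F^m .$$

The class of $\Lambda$ in $H^{2m}(Y,Y\setminus\Lambda)$ gives a flat section $[\Lambda]$ of $H^{2m}(Y,U_s)$ with $\rho[\Lambda]=C_s$. Let $\partial^*\colon H^n(U_s)\to H^{2m}(Y,U_s)$ be the coboundary, and put
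$$\beta_s=\frac1d\big(\partial^*\gamma_s+e[\Lambda]\big).$$
Then $\rho(\beta_s)=z_s$. By Proposition 4.3 and Theorem 3.1, $\beta_{s_0}$ takes integer values on $H_{2m}(Y,U)$.

Its value on a linear subspace $\mathbb P^m\subset Y$ is $e/d$. Hence $d$ divides $e$.

Suppose now that $z$ is homologically trivial, so $e=0$. The boundary map $H_{2m}(Y,U)\to H_n(U)$ is surjective, because $H_n(Y)=0$. So $\gamma_{s_0}/d$ takes integer values on $H_n(U)$. It is therefore the image of an integral lift of $z$, and it lies in $F^m$. Hence $AJ(z)=0$. This proves Theorem 1.4.

For $r=1$, the inequality $d\ge2+\frac4{m-1}$ says that $(m-1)(d-2)\ge4$, while (1) says that $(m-1)(d-2)\ge3$. So Theorem 1.1 follows from Theorem 1.4 and the Green–Voisin theorem. ∎

### 5.3. Proof of Theorem 1.3

Take the degrees large enough for Nori's theorem and Proposition 4.1. Let $z$ be a cycle of codimension $m$ on $X$, and spread out its support as in §5.1.

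Since $2m+1\le2n$, Nori's theorem shows that
$$H^{2m}(Y\times S,\mathcal U)\to H^{2m}(\mathcal X_S,\mathcal U)$$
is an isomorphism of mixed Hodge structures. The target has type $(m,m)$. So the spread-out cycle has a rational preimage in $F^m$. Restricting it to fibres gives a flat section $\beta_s\in H^{2m}(Y,U_s)\cap F^m$ with $\rho(\beta_s)=z_s$.

By Theorem 3.1 and universal coefficients, $\beta_{s_0}$ lifts to $H^{2m}(Y,U;\mathbb Z)$. The lift restricts to $z$ in the torsion-free group $H^{2m}(X,U;\mathbb Z)$.

We now use relative Deligne–Beilinson cohomology [EV, §§4, 7]. Its long exact sequence shows that an integral class whose complex image lies in $F^m$ lifts to it. So we obtain $\hat\beta\in H^{2m}_{\mathcal D}(Y,U;\mathbb Z(m))$. Consider the commutative square
$$\begin{array}{ccc}
H^{2m}_{\mathcal D}(Y,U;\mathbb Z(m))&\longrightarrow&H^{2m}_{\mathcal D}(Y,\mathbb Z(m))\\
\downarrow&&\downarrow\\
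H^{2m}_{\mathcal D}(X,U;\mathbb Z(m))&\longrightarrow&H^{2m}_{\mathcal D}(X,\mathbb Z(m)).
\end{array}$$
The lower left group maps isomorphically to $H^{2m}(X,U;\mathbb Z(m))$, the group of cycles supported on $Z$. Under this identification the bottom arrow is $\mathrm{cl}_{\mathcal D}$, and $\hat\beta$ maps to $z$. Hence $\mathrm{cl}_{\mathcal D}(z)$ is the restriction of a class on $Y$. ∎

### 5.4. Proof of Corollary 1.5

Let $\mathbb L=MU^*(\mathrm{pt})$ be the Lazard ring. By [HQ, §§4.3, 7.2], the map $\Omega^*(X)\to MU^{2*}_{\mathcal D}(*)(X)$ is $\mathbb L$-linear and compatible with $\mathrm{cl}_{\mathcal D}$. The kernel of $MU^{2p}_{\mathcal D}(p)(X)\to MU^{2p}(X)$ is
$$J^{2p-1}_{MU}(X)\cong MU^{2p-1}(X)\otimes\mathbb R/\mathbb Z .$$

The integral cohomology of $X$ is torsion-free, and its odd part is $H^3$. So the Atiyah–Hirzebruch spectral sequence degenerates. It gives $J^5_{MU}(X)=0$, $J^3_{MU}(X)\cong J^3(X)$ and $MU^6(X)=H^6(X,\mathbb Z)$. It also shows that the kernel of $MU^4(X)\to H^4(X,\mathbb Z)$ is generated by $[\mathbb P^1]\cdot[\mathrm{pt}]$.

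By [LM], $\Omega^*(X)\otimes_{\mathbb L}\mathbb Z=CH^*(X)$, and $\Omega^p(X)=0$ for $p>3$. Hence any homogeneous lifts of generators of $CH^*(X)$ generate $\Omega^*(X)$ over $\mathbb L$. By the Lefschetz theorem and Theorem 1.1(1), we may take the four classes in the statement, together with lifts of the homologically trivial cycles of codimension $2$ and $3$.

The latter lifts can be chosen to vanish in $MU^*(X)$, after subtracting multiples of $[\mathbb P^1]\cdot[\mathrm{pt}]$ in codimension $2$. Their images then lie in $J^3_{MU}(X)$ or $J^5_{MU}(X)$. They vanish by Theorem 1.1(2) and the identifications above.

So the four classes generate the image. They are linearly independent over $\mathbb L$ even in $MU^*(X)$, since their classes in $H^*(X,\mathbb Q)$ are linearly independent. ∎

## References

[BE] S. Bloch, H. Esnault, *The coniveau filtration and non-divisibility for algebraic cycles*, Math. Ann. 304 (1996).

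[CCZ] N. Chen, B. Church, J. Zhao, *Curves on complete intersections and measures of irrationality*, arXiv:2406.12101.

[De] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971) and 44 (1974).

[DHS] O. Debarre, K. Hulek, J. Spandaw, *Very ample linear systems on abelian varieties*, Math. Ann. 300 (1994).

[DM] O. Debarre, L. Manivel, *Sur la variété des espaces linéaires contenus dans une intersection complète*, Math. Ann. 312 (1998).

[EV] H. Esnault, E. Viehweg, *Deligne–Beilinson cohomology*, in: Beilinson's Conjectures on Special Values of L-Functions, Academic Press, 1988.

[GH] P. Griffiths, J. Harris, *On the Noether–Lefschetz theorem and some remarks on codimension-two cycles*, Math. Ann. 271 (1985).

[GM] M. Green, S. Müller-Stach, *Algebraic cycles on a general complete intersection of high multi-degree of a smooth projective variety*, Compositio Math. 100 (1996).

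[Gr] M. Green, *Griffiths' infinitesimal invariant and the Abel–Jacobi map*, J. Differential Geom. 29 (1989); and *Infinitesimal methods in Hodge theory*, in: Lecture Notes in Math. 1594, Springer, 1994.

[HQ] M. J. Hopkins, G. Quick, *Hodge filtered complex bordism*, J. Topology 8 (2015).

[Ja] U. Jannsen, *Mixed Motives and Algebraic K-Theory*, Lecture Notes in Math. 1400, Springer, 1990.

[Ko] J. Kollár et al., *Trento examples*, in: Classification of Irregular Varieties, Lecture Notes in Math. 1515, Springer, 1992.

[La] K. Lamotke, *The topology of complex projective varieties after S. Lefschetz*, Topology 20 (1981).

[LM] M. Levine, F. Morel, *Algebraic Cobordism*, Springer, 2007.

[Na] J. Nagel, *The Abel–Jacobi map for complete intersections*, Indag. Math. 8 (1997); and *Effective bounds for Hodge-theoretic connectivity*, J. Algebraic Geom. 11 (2002).

[No] M. Nori, *Algebraic cycles and Hodge theoretic connectivity*, Invent. Math. 111 (1993).

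[Pa] M. Paulsen, *On the degree of algebraic cycles on hypersurfaces*, arXiv:2109.06303.

[V1] C. Voisin, *Sur une conjecture de Griffiths et Harris*, in: Lecture Notes in Math. 1389, Springer, 1989.

[V2] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press, 2003.

[V3] C. Voisin, *On the stable birational type of Fano threefolds*, arXiv:2611.14417.

[Wu] X. Wu, *On a conjecture of Griffiths–Harris generalizing the Noether–Lefschetz theorem*, Duke Math. J. 60 (1990).
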